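\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage[width=16cm, height=22cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{notation}[proposition]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
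\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Wit}{\mathrm{Wit}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\high}{\mathrm{high}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Witten Genus as a Cutoff-Free Path Integral\\ and Localization on Double Loop Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct the path integral of two-dimensional $\mathcal{N}=(0,1)$ linear sigma models on a flat torus, coupled to flat abelian gauge fields, with the ultraviolet cutoff removed. It is a supersymmetric functional on differential forms on a double loop space, and it obeys a Duistermaat-Heckman type formula in which the Witten class of the vacuum manifold takes the place of the $\hat{A}$-class. Every rational string bordism class has a multiple that is the class of such a vacuum manifold. Hence the Witten genus of every closed string manifold is, up to a positive integer factor, the value of a cutoff-free two-dimensional path integral.
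\end{abstract}

\tableofcontents

\section{Introduction}

Building on ideas of Witten and Alvarez-Gaum\'e \cite{AG}, Atiyah \cite{At} and Bismut \cite{Bi} read the path integral of supersymmetric quantum mechanics as the integral of a differential form over the loop space of a spin manifold $X$. A formal application of the Duistermaat-Heckman formula then produces the $\hat{A}$-genus. G\"uneysu and Ludewig \cite{GL}, in conjunction with Hanisch and Ludewig \cite{HL}, made this a theorem. They define an integral $I$ on iterated integrals and show that
\begin{equation}\label{OneDim}
 I[\xi]=(2\pi)^{-\dim(X)/2}\int_X\hat{A}(X)\wedge\xi|_X
\end{equation}
for equivariantly closed $\xi$. Witten \cite{W1} proposed the same mechanism one dimension higher. The circle is replaced by a flat torus $\Sigma$, spin manifolds by string manifolds, and the answer is a modular form, the Witten genus. It is therefore natural to ask:
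\begin{align*}
&\text{\em Is there a two-dimensional path integral, defined without a cutoff,}\\
&\text{\em which localizes to the Witten genus of a manifold?}
\end{align*}

Two difficulties arise that are absent from \eqref{OneDim}. The fields are distributions, so that the action must be renormalized, and the fermions are chiral, so that the integral may be anomalous. The treatments of the Witten genus on double loop space that we know of either define the integral by its fixed point formula \cite{BE,CFL} or work in perturbation theory \cite{Co}; see \cite{DH} for the relevant differential forms. On the non-perturbative side, Jaffe, Lesniewski and Weitsman \cite{JLW1,JLW2,JL} constructed Wess-Zumino models and computed their index, and Jaffe \cite{Ja} obtained the elliptic genus of twisted $\mathcal{N}=2$ models. In these theories the classical vacua are isolated points, and characteristic classes do not appear.

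\medskip

We answer the question using the \emph{linear} presentation of a sigma model, which is standard in physics \cite{W3,GJW,BYZ}. Its data are two real representations $V$, $W$ of a torus $T=\mathrm{U}(1)^r$ and an equivariant polynomial $f:V\to W$. The manifold is recovered as the space of vacua,
\begin{equation*}
 X=f^{-1}(0)/T .
\end{equation*}
The gauge group cannot be dispensed with: for trivial $T$, the manifold $X$ is stably parallelizable and has no Pontryagin numbers. Flat $T$-connections on $\Sigma$ are parametrized by points $u$ of an abelian variety $\Jac=(\C/\Gamma)^r$. Each of them gives a Cauchy-Riemann operator $K$, its conjugate $\bar{K}$, and the action
\begin{equation}\label{Action}
\begin{aligned}
 S={}&\tfrac12\la\phi,K\bar{K}\phi\ra+\tfrac12\la\psi,\bar{K}\psi\ra+\tfrac12\sum\nolimits_\alpha\lambda_\alpha\la\phi,H_\alpha\psi\ra\\
 &+\tfrac12\la\chi,K\chi\ra+\la\chi,f'(\phi)\psi\ra+\tfrac12\|f(\phi)\|^2 .
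\end{aligned}
\end{equation}
Here $\phi:\Sigma\to V$ is a double loop, $\psi=d\phi$ is its differential, $\chi$ is a $W$-valued fermion, $\lambda_\alpha=d\bar{u}_\alpha$, and the $H_\alpha$ generate the action of $T$. The functional to be constructed is
\begin{equation}\label{Formal}
 I[\xi]\stackrel{\text{formally}}{=}\int\xi\,e^{-S}\,\mathcal{D}\phi\,\mathcal{D}\psi\,\mathcal{D}\chi .
\end{equation}
It takes an \emph{observable} $\xi$, that is, a polynomial differential form on the double loop space depending on $u$, to a Dolbeault form in $u$. Supersymmetry is the equivariant differential $Q=\bar\partial+d+\iota_K$.

In \S\ref{SectionModels}, we define approximations $I_\eps$ to \eqref{Formal}, in which the interaction ignores frequencies larger than about $1/\eps$. The only counterterm is the Wick ordering of $f$. We assume throughout that $f$ dominates its derivatives at infinity, see \eqref{Confining}. No smallness of $f$ or of $\Sigma$ is assumed.

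\begin{theoremA}
For every observable $\xi$, the limit $I[\xi]=\lim_{\eps\to0}I_\eps[\xi]$ exists locally uniformly in $u$, and it does not depend on the cutoff function. For fixed $u$ and each monomial $\pi$ in the differentials of the Fourier modes, $\Phi\mapsto I[\Phi\pi]$ is integration against a density, with all moments finite, relative to a Gaussian free field.
\end{theoremA}

The bosonic energy and the fermionic Pfaffian both diverge as $\eps\to0$. Thm.~A rests on an exact cancellation between the two, which we exhibit in every order of the Wiener chaos; see \eqref{Cancellation}.

The anomaly is measured by the \emph{level} $\kappa$, the quadratic form on the Lie algebra of $T$ that represents $p_1(V-W)$. Under large gauge transformations, $I$ transforms like an explicit quotient $E(u)$ of Weierstrass functions. We call $\xi$ \emph{admissible} if $E\xi$ is invariant under these transformations.

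\begin{theoremB}
The functional $I$ is supersymmetric, $I[Q\xi]=\bar\partial I[\xi]$ in the sense of distributions. If $\xi$ is admissible, then $I[\xi]$ descends to $\Jac$. The observable $1$ is admissible if and only if $\kappa=0$.
\end{theoremB}

Suppose now that the model is \emph{geometric}, meaning that $0$ is a regular value of $f$ and that $T$ acts freely on $f^{-1}(0)$. Then $X$ is a closed oriented manifold, and it is string if $\kappa=0$. Restriction to constant double loops turns a closed observable $\xi$ into a differential form $\xi_X$ on $X$. The counterpart of \eqref{OneDim} is the following.

\begin{theoremC}
For a geometric model and every admissible observable with $Q\xi=0$,
\begin{equation}\label{LocIntro}
 \int_{\Jac}I[\xi]=\int_X\Wit(X)\wedge\xi_X .
\end{equation}
In particular, if $\kappa=0$, the partition function $\int_\Jac I[1]$ is the Witten genus of $X$.
\end{theoremC}

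It remains to see which manifolds occur.

\begin{theoremD}
Let $Y$ be a closed string manifold of dimension $4k$, $k\geq2$. There are an integer $N\geq1$ and a geometric model with $\kappa=0$ whose vacuum manifold has $N$ times the Pontryagin numbers of $Y$. For this model and every flat torus $\Sigma$,
\begin{equation*}
 \int_\Jac I[1]=N\int_Y\Wit(Y).
\end{equation*}
\end{theoremD}

To our knowledge, this is the first time that a non-zero Witten genus of a manifold is obtained non-perturbatively from a two-dimensional path integral without cutoff. Other admissible observables give the two-variable elliptic genus of every compact Calabi-Yau manifold (Example~\ref{ExampleCY}).

\medskip

The scope of these results is limited in three ways. The fields $\phi$, $\psi$, $\chi$ are fully dynamical, but the gauge field is flat; this corresponds to zero gauge coupling, and we do not construct a fluctuating Maxwell field. We also do not construct the non-linear sigma model with target $X$, which is expected to be the low energy limit. Finally, Thm.~D reproduces $Y$ only up to rational bordism and a multiple.

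Several ingredients are taken from earlier work. The reduction of elliptic genera to integrals over $\Jac$, with the $d\bar{u}_\alpha$ as fermionic zero modes, is due at a physical level of rigor to Benini, Eager, Hori and Tachikawa \cite{BEHT}. It was extended to $\mathcal{N}=(0,1)$ by Bao, Yamazaki and Zhou \cite{BYZ}, under hypotheses on the quadratic part of $f$ that we do not need. The use of regularized determinants together with Nelson's argument \cite{Ne} follows Seiler \cite{Se} and Jaffe and Lesniewski \cite{JL}. The $\chi$-integral is the Thom form of Mathai and Quillen \cite{MQ}, and the last step in the proof of Thm.~C is a Dolbeault version of a computation of Witten \cite{W2}.

\medskip

The paper is organized as follows. Models and cutoff integrals are defined in \S\ref{SectionModels}. We integrate out the fermions in \S\ref{SectionGaussian} and prove Thm.~A in \S\ref{SectionCutoff}. Thm.~B and a homotopy invariance are the subject of \S\ref{SectionAnomaly}. Thm.~C is proved in \S\ref{SectionLocalization}, and Thm.~D in \S\ref{SectionRealization}.

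\medskip

\textit{Conventions.} Differential forms are complex valued, and in fiber integrals the $d\bar{u}_\alpha$ are moved to the left. The bracket $\la\cdot,\cdot\ra$ is the complex \emph{bilinear} extension of a real inner product, and $\top$ is the corresponding transpose. We write $\|\cdot\|$ for Hilbert space norms, $\|\cdot\|_s$ for Schatten norms, and $\la p\ra=1+|p|$. Positive constants $c$, $C$, $N$ in estimates may change from line to line.

\section{Linear Sigma Models and their Cutoff Integrals}\label{SectionModels}

Fix $T=\mathrm{U}(1)^r$ and a lattice $\Gamma\subset\C$, with Weierstrass function
\begin{equation*}
 \sigma(x)=x\prod_{p\in\Gamma\setminus0}\Bigl(1-\frac{x}{p}\Bigr)e^{x/p+x^2/2p^2}.
\end{equation*}
For $a\in\Z^r$, let $L_a$ be the complex line of weight $a$, and put $a(u)=\sum_\alpha a_\alpha u_\alpha$ for $u\in\C^r$.

\subsection{Models and Vacuum Manifolds}

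\begin{definition}[Linear sigma model]
A \emph{model} consists of orthogonal representations
\begin{equation*}
 V=V^T\oplus\bigoplus_{a\in\mathcal{A}}L_a,\qquad W=W^T\oplus\bigoplus_{b\in\mathcal{B}}L_b,
\end{equation*}
where $\mathcal{A}$, $\mathcal{B}$ are finite lists of non-zero weights and $V^T$, $W^T$ are oriented, together with an equivariant polynomial $f:V\to W$ such that for some $0<\delta<1$,
\begin{equation}\label{Confining}
 |v|+\sum_{n\geq1}|D^nf(v)|\leq C\bigl(1+|f(v)|\bigr)^{1-\delta}\qquad\text{for all }v\in V .
\end{equation}
Its \emph{level} is $\kappa(u)=\sum_{a\in\mathcal{A}}a(u)^2-\sum_{b\in\mathcal{B}}b(u)^2$. The model is \emph{geometric} if $0$ is a regular value of $f$ and $T$ acts freely on $P=f^{-1}(0)$. In this case, $X=P/T$ is its \emph{vacuum manifold}.
\end{definition}

We denote the degree of $f$ by $d_f$. Condition \eqref{Confining} holds with $\delta=1/d_f$ if $d_f\geq2$ and the top degree part of $f$ has no zero on the unit sphere. It implies that $P$ is compact.

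In a geometric model, we use the same letter for a representation and for the associated bundle over $X$. Then
\begin{equation}\label{Tangent}
 TX\oplus\R^r\oplus W\cong V .
\end{equation}
This orients $X$, up to an overall sign depending only on $r$, $\dim V$ and $\dim W$, which we fix in \S\ref{SectionLocalization}. If $\kappa=0$, then $X$ is string. Indeed, reducing $\kappa$ modulo two gives $\sum a\equiv\sum b$, so $V-W$ is spin over $BT$, and twice its class $\tfrac12p_1$ vanishes in the torsion-free group $H^4(BT;\Z)$.

The \emph{Witten class} $\Wit$ is the stable multiplicative class of real vector bundles whose value on a complex line bundle $L$ is $x/\sigma(x)$, where $x=2\pi i\,c_1(L)$. For $\Gamma=2\pi i(\Z+\tau\Z)$ and a string manifold $X$, the number $\int_X\Wit(X)$ is $(2\pi i)^{\dim(X)/2}$ times the usual $q$-expansion of the Witten genus \cite{HBJ}. With $x_\alpha=2\pi i\,c_1$ of the $\alpha$-th basic line bundle, \eqref{Tangent} gives
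\begin{equation}\label{WittenClass}
 \Wit(X)=E_1(x),\qquad E_1(u):=\prod_{a\in\mathcal{A}}\frac{a(u)}{\sigma(a(u))}\prod_{b\in\mathcal{B}}\frac{\sigma(b(u))}{b(u)} .
\end{equation}

\subsection{Forms on the Double Loop Space}

Let $\Sigma$ be the flat torus with characters $e_p(\zeta)=e^{i\operatorname{Re}(\bar{p}\zeta)}$, $p\in\Gamma$, equipped with its Haar probability measure. Put $\F(V)=C^\infty(\Sigma,V)$. Choose an orthonormal basis of \emph{modes} $v_j=e_{p_j}\nu_j$ of its complexification, where $\nu_j\in V\otimes\C$ is a vector of weight $a_j$, such that the basis is closed under conjugation, $v_{-j}=\bar{v}_j$. We write $\phi=\sum_j\phi_jv_j$. For $u\in\C^r$, set
\begin{equation*}
 q_j=p_j+a_j(u),\qquad Kv_j=q_jv_j,\qquad\bar{K}v_j=\bar{q}_jv_j,\qquad H_\alpha=\partial\bar{K}/\partial\bar{u}_\alpha .
\end{equation*}
These operators are skew with respect to $\la\cdot,\cdot\ra$, and $K\bar{K}$ is the Laplacian of the flat connection determined by $u$. As a linear vector field, $K$ is the action of an element of the complexified Lie algebra of $\Sigma\times T$, which depends holomorphically on $u$. All of this applies to $W$ as well.

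We consider forms on $\C^r\times\F(V)$ modulo the $du_\alpha$, with the odd derivation
\begin{equation*}
 Q=\bar\partial+d+\iota_K,
\end{equation*}
where $\bar\partial$ acts on $u$ and $d$ on $\phi$. Its square is the Lie derivative along $K$. An \emph{observable} is a form which, over each compact subset of $\C^r$, is a polynomial in the $d\bar{u}_\alpha$ and in finitely many $\phi_j$ and $d\phi_j$, with coefficients smooth in $u$.

Let $V_R\subset\F(V)$ be the space of real fields with $|p_j|\leq R$. It is the sum of the constants $V^T$ and of invariant complex \emph{lines} $\ell$. A line has a momentum $p_\ell$ and a weight $a_\ell$. Either $a_\ell\in\mathcal{A}$, or $a_\ell=0$ and $p_\ell$ lies in a fixed set of representatives of $(\Gamma\setminus0)/\pm1$. It has a coordinate $z$ with $\|\phi\|^2=2|z|^2$, on which $K$ acts by $q=q_\ell=p_\ell+a_\ell(u)$. This orients $V_R$. We define $W_R$ in the same way, and we write $\eu(q)=iq/2\pi$.

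The first line of \eqref{Action} is $Q\theta$, for the invariant one-form $\theta=\frac12\la\phi,\bar{K}d\phi\ra$. On a line,
\begin{equation*}
 Q\theta=|q|^2|z|^2+\bar{q}\,d\bar{z}\,dz+\tfrac12d\bar{q}\,(\bar{z}\,dz-z\,d\bar{z}).
\end{equation*}
The last term has square zero, so
\begin{equation}\label{FreeLine}
 \int_\ell e^{-tQ\theta}=\frac{1}{\eu(q)}\qquad\text{for }t>0,\ q\neq0 .
\end{equation}
Integrating out $\chi$ from the second line of \eqref{Action} yields, up to normalization, the pullback under $f$ of the \emph{Thom form} $\Th$ on $W_R$. This is the product of the forms
\begin{equation}\label{Thom}
 \frac{i}{2\pi}e^{-|w|^2}(q-d\bar{w}\,dw)\qquad\text{and}\qquad\frac{1}{\sqrt{2\pi}}e^{-w^2/2}dw,
\end{equation}
taken over the lines and over an oriented orthonormal basis of $W^T$, respectively. One checks directly that each factor is $Q$-closed and has integral one.

\subsection{The Cutoff Integral}

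Fix $\rho\in C_c^\infty(\R)$ with $0\leq\rho\leq1$ and $\rho=1$ near zero. For $\eps>0$, put
\begin{equation*}
 \rho_\eps=\rho(\eps^2K\bar{K}),\qquad c_\eps=\sum_{p\in\Gamma\setminus0}\frac{\rho(\eps^2|p|^2)^2}{|p|^2},\qquad f_\eps=e^{-c_\eps\Delta/2}f,
\end{equation*}
where $\Delta=\sum\partial_i^2$ is the Laplacian of $V$. With $\phi_\eps=\rho_\eps\phi$, the regularized interaction is
\begin{equation*}
 F_\eps:\F(V)\longrightarrow\F(W),\qquad F_\eps(\phi)(\zeta)=f_\eps\bigl(\phi_\eps(\zeta)\bigr).
\end{equation*}
Locally in $u$, it depends on finitely many modes and takes values in some $W_R$. It is $\Sigma\times T$-equivariant for each $u$. Hence pullback along $(u,\phi)\mapsto(u,F_\eps(\phi))$, which we denote by $F_\eps^*$, commutes with $Q$.

\begin{definition}[Cutoff integral]
For an observable $\xi$ and $\eps,t,t'>0$, we set
\begin{equation}\label{DefI}
 I_\eps^{t,t'}[\xi]=\lim_{R\to\infty}\mathcal{N}_R\int_{V_R}\xi\wedge(t'F_\eps)^*\Th\wedge e^{-tQ\theta},\qquad I_\eps=I_\eps^{1,1}.
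\end{equation}
The normalization is
\begin{equation*}
 \mathcal{N}_R=\exp\Bigl(-\frac{\kappa(u)}{2}\sum_{0<|p|\leq R}p^{-2}\Bigr)\prod_{\ell\subset V_R,\,p_\ell\neq0}\eu(p_\ell)\prod_{\ell\subset W_R,\,p_\ell\neq0}\eu(p_\ell)^{-1}.
\end{equation*}
\end{definition}

Note that $\mathcal{N}_R$ is a constant if $\kappa=0$. Over a given compact subset of $\C^r$, call a line \emph{inactive} if $q_\ell$ has no zero, if neither $\xi$ nor $F_\eps$ depends on it, and if $F_\eps$ has no component in it. All but finitely many lines are inactive. Put
\begin{equation*}
 E(u)=\prod_{b\in\mathcal{B}}\eu\bigl(\sigma(b(u))\bigr)\prod_{a\in\mathcal{A}}\eu\bigl(\sigma(a(u))\bigr)^{-1}.
\end{equation*}

\begin{lemma}\label{LemmaCutoff}
The limit \eqref{DefI} exists and is a smooth form on $\C^r$, and $I_\eps^{t,t'}[Q\xi]=\bar\partial I_\eps^{t,t'}[\xi]$. On the dense open set where no $q_\ell$ vanishes, we have for all large $R$
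\begin{equation}\label{Factorization}
 I_\eps^{t,t'}[\xi]=\frac{\prod_{\ell\subset V_R}\eu(q_\ell)}{\prod_{\ell\subset W_R}\eu(q_\ell)}\int_{V_R}E\xi\wedge(t'F_\eps)^*\Th\wedge e^{-tQ\theta},
\end{equation}
and the right hand side does not change when inactive lines are added or removed.
\end{lemma}

\begin{proof}
The integrand is a polynomial times $\exp(-\frac{t}{2}\la\phi,K\bar{K}\phi\ra-\frac{t'^2}{2}\|F_\eps\|^2)$. By \eqref{Confining}, we have $|f_\eps(v)|\geq|v|-C$. Since $|q|^2+\rho(\eps^2|q|^2)^2$ is bounded away from zero,
\begin{equation}\label{Coercive}
 \la\phi,K\bar{K}\phi\ra+\|F_\eps(\phi)\|^2\geq c\|\phi\|^2-C,
\end{equation}
locally uniformly in $\eps>0$. So the integrals converge with all derivatives, and Stokes' theorem applies. The form $(t'F_\eps)^*\Th\wedge e^{-tQ\theta}$ is $Q$-closed, the image of $\iota_K$ has no component of top degree on $V_R$, and $\mathcal{N}_R$ is holomorphic. This gives the identity for $Q\xi$.

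By \eqref{FreeLine} and \eqref{Thom}, an inactive line contributes the factor $\eu(q_\ell)^{-1}$ if it lies in $V_R$, and $\eu(q_\ell)$ if it lies in $W_R$. The remaining claims follow because
\begin{equation*}
 \prod_{0<|p|\leq R}\Bigl(1+\frac{x}{p}\Bigr)e^{x^2/2p^2}\longrightarrow\frac{\sigma(x)}{x}
\end{equation*}
locally uniformly in $x$.
\end{proof}

\section{The Gaussian Representation}\label{SectionGaussian}

In this section, we rewrite $I_\eps$ as the expectation of a Pfaffian. Fix a compact set $\mathcal{K}\subset\C^r$. By linearity, it is enough to consider $\xi=\Phi\pi$, where $\Phi$ is a polynomial in the $\phi_j$ and $\pi$ is a monomial in the $d\phi_j$. All estimates in this section and the next are uniform in $u\in\mathcal{K}$. We also fix an exponent
\begin{equation*}
 1<s<2\qquad\text{with}\qquad s(1-\delta)<1 .
\end{equation*}

We begin with a bound that is independent of the dimension. Let $J$ be a skew, unitary operator on the complexification of a finite-dimensional Euclidean space, and let $\E_J$ be the normalized Berezin integral with weight $e^{-\la\eta,J\eta\ra/2}$. For a skew operator $M$ and vectors $h_1,\dots,h_n$, put
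\begin{equation*}
 \Pi(M;h_1,\dots,h_n)=e^{-\frac12\Tr(J^{-1}M)}\,\E_J\bigl[\la h_1,\eta\ra\cdots\la h_n,\eta\ra e^{-\frac12\la\eta,M\eta\ra}\bigr].
\end{equation*}
This is unchanged if one adds a $J$-invariant orthogonal summand on which $M$ vanishes and in which the $h_i$ have no component.

\begin{lemma}[Pfaffian bound]\label{LemmaPfaffian}
There are constants $C_0=C_0(s)$ and $C=C(n,s)$ such that
\begin{equation*}
 \bigl|\Pi(M;h_1,\dots,h_n)\bigr|\leq C\|h_1\|\cdots\|h_n\|\exp\bigl(C_0\|M\|_s^s\bigr).
\end{equation*}
Moreover, on sets where $\|M\|_s$ and the $\|h_i\|$ are bounded, $\Pi$ is Lipschitz in these norms, with a constant independent of the dimension.
\end{lemma}

\begin{proof}
For $n=0$, the Berezin integral is $\Pf(J+M)/\Pf(J)$. Hence $\Pi(M)^2=\prod_i(1+\mu_i)e^{-\mu_i}$, where the $\mu_i$ are the eigenvalues of $J^{-1}M$. The claim follows from $|(1+\mu)e^{-\mu}|\leq e^{C|\mu|^s}$ and Weyl's inequality $\sum|\mu_i|^s\leq\|M\|_s^s$, see \cite{Si}.

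For odd $n$, we have $\Pi=0$. For $n=2m$ and unit vectors $h_i$, define a skew operator $M_z$ by $\la\eta,M_z\eta\ra=-2\sum_iz_i\la h_{2i-1},\eta\ra\la h_{2i},\eta\ra$. Then $\Pi(M;h_1,\dots,h_n)$ is the coefficient of $z_1\cdots z_m$ in $\Pi(M+M_z)e^{\Tr(J^{-1}M_z)/2}$. As $\|M_z\|_1\leq n$ for $|z_i|\leq1$, Cauchy's estimate gives the bound. The Lipschitz property is another application of Cauchy's estimate, since $\Pi$ is holomorphic.
\end{proof}

\begin{notation}[Low and high modes]
Choose $R_0\geq2$ such that $\pi$ involves only modes with $|p_j|\leq R_0$, and such that $|a(u)|\leq R_0/2$ for all weights $a$ of $V$ and $W$ and all $u\in\mathcal{K}$. A mode is \emph{low} if $|p_j|\leq R_0$, and \emph{high} otherwise. Let $\Lambda$ act by $\Lambda_j=1$ on low modes and by $\Lambda_j=|q_j|$ on high modes, so that $\Lambda_j$ is comparable to $\la p_j\ra$. We denote by $\mu$ the centered Gaussian measure on $V$-valued distributions with covariance $\Lambda^{-2}$, so that $\E[\phi_j\phi_k]=\delta_{j,-k}\Lambda_j^{-2}$. On $\F(W)$, let $G$ be $K^{-1}$ on the high modes and zero on the low ones.
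\end{notation}

From now on, $\eps$ is so small that $\rho_\eps=1$ on the low modes, and $R=R(\eps)$ is so large that all lines with $|p_\ell|>R$ are inactive. In the variables $\eta=\Lambda^{1/2}d\phi$, the two kinetic operators become
\begin{equation*}
 J=\Lambda^{-1/2}\bar{K}\Lambda^{-1/2}\big|_{\high},\qquad\U=\Lambda^{1/2}G\Lambda^{1/2}.
\end{equation*}
The first is unitary, and the second has norm at most one. Let $m_\eps$ be multiplication by $f_\eps'(\phi_\eps)$, and define
\begin{equation*}
 D_\eps=\Lambda^{-1/2}m_\eps\Lambda^{-1/2},\qquad b_{\eps,\alpha}=\Lambda^{1/2}\frac{\partial\rho_\eps}{\partial\bar{u}_\alpha}\phi,\qquad\Xi_\eps(\eta,\lambda)=D_\eps\Bigl(\rho_\eps\eta+\sum_\alpha\lambda_\alpha b_{\eps,\alpha}\Bigr).
\end{equation*}
Thus $\Xi_\eps$ is an operator from $L^2(\Sigma,V\otimes\C)\oplus\C^r$ to $L^2(\Sigma,W\otimes\C)$, and the chain rule gives
\begin{equation}\label{ChainRule}
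 (d+\bar\partial)F_\eps=\Lambda^{1/2}\Xi_\eps(\eta,d\bar{u}).
\end{equation}
Let $M_\eps$ be the compression of $\Xi_\eps^\top\U\Xi_\eps$ to the high modes. By H\"older's inequality,
\begin{equation}\label{MBound}
 \|M_\eps\|_s^s\leq\|D_\eps\|_{2s}^{2s},\qquad\|M_\eps\|_1\leq\|D_\eps\rho_\eps\|_2^2 .
\end{equation}
Finally, let $y_{\eps,\alpha}$ be the truncation of $\Lambda^{-1/2}H_\alpha\phi$ to $|p_j|\leq R$, and set
\begin{equation*}
 U_\eps=\tfrac12\|F_\eps\|^2-\tfrac12\Tr(J^{-1}M_\eps),\qquad\Theta=\tfrac12\bigl\la\phi_\low,(1-K\bar{K})\phi_\low\bigr\ra .
\end{equation*}

\begin{proposition}[Gaussian representation]\label{PropGaussian}
We have
\begin{equation*}
 I_\eps[\Phi\pi]=\int\Phi\,\Psi_\eps\,d\mu,\qquad\Psi_\eps=e^{\Theta-U_\eps}\Pi_\eps .
\end{equation*}
Here $\Pi_\eps$ is a finite linear combination of products, each consisting of one factor $\Pi(M_\eps;h_1,\dots,h_n)$ and some of the scalars
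\begin{equation*}
 \la e,\Xi_\eps e'\ra,\qquad\la\Xi_\eps e,\U\Xi_\eps e'\ra,\qquad\la y_{\eps,\alpha},e\ra .
\end{equation*}
Each $h_i$ is the high part of $\Xi_\eps^\top e$, of $\Xi_\eps^\top\U\Xi_\eps e$, or of $y_{\eps,\alpha}$. The vectors $e$, $e'$ are low modes or standard basis vectors of $\C^r$. The form of this combination does not depend on $\eps$, and its coefficients are continuous forms in $u$.
\end{proposition}

\begin{proof}
On a high line of $W_R$, the Thom form equals $\eu(q)\exp(-|w|^2-d\bar{w}\,dw/q)$. Using \eqref{ChainRule} and writing $\Xi=\Xi_\eps(\eta,d\bar{u})$, the integrand of \eqref{DefI} is therefore the product of the factors $\eu(q)$ for these lines, of
\begin{equation*}
 \Phi\,\exp\Bigl(-\tfrac12\la\phi,\Lambda^2\phi\ra+\Theta-\tfrac12\|F_\eps\|^2\Bigr)\exp\Bigl(-\tfrac12\la\eta,J\eta\ra-\tfrac12\la\Xi,\U\Xi\ra+\tfrac12\sum_\alpha d\bar{u}_\alpha\la y_{\eps,\alpha},\eta\ra\Bigr),
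\end{equation*}
and of a fixed polynomial in the low components of $\eta$ and $\Xi$. Expand in the finitely many odd variables $\eta_\low$ and $d\bar{u}$, and take the coefficient of top degree in $\eta_\low$. The Berezin integral over the high components of $\eta$ then produces terms $e^{\Tr(J^{-1}M_\eps)/2}\,\Pi(M_\eps;h_1,\dots,h_n)$, multiplied by scalars of the listed kinds.

Normalizing the Gaussian and the Berezin integral on a high line of $V_R$ yields the factor $\eu(q)^{-1}$, by \eqref{FreeLine}. As in Lemma~\ref{LemmaCutoff}, the factors $\eu(q)^{\pm1}$ of all high lines combine with $\mathcal{N}_R$ to a holomorphic function of $u$ that does not depend on $\eps$.
\end{proof}

\section{Removing the Cutoff}\label{SectionCutoff}

The following estimate is the analytic core of the paper. We keep the notation of \S\ref{SectionGaussian}.

\begin{theorem}[Main estimate]\label{ThmEstimate}
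There are $\eps_0,c,C,N>0$ such that the following holds for $0<\eps'\leq\eps\leq\eps_0$ and $k\geq2$.
\begin{enumerate}
\item[\textup{(i)}] The norms in $L^k(\mu)$ of
\begin{equation*}
 U_\eps-U_{\eps'},\qquad\|D_\eps-D_{\eps'}\|_{2s},\qquad\|\Xi_\eps-\Xi_{\eps'}\|_{2s}
\end{equation*}
are at most $Ck^N\eps^c$. Those of $\|D_\eps\|_{2s}$ and $\|\Xi_\eps\|_{2s}$ are at most $Ck^N$. This remains true if the objects with index $\eps'$ are defined with a second cutoff function.
\item[\textup{(ii)}] For every $\phi$,
\begin{equation*}
 \widetilde{U}_\eps:=U_\eps-\Theta-C_0\|D_\eps\|_{2s}^{2s}\geq-C|\log\eps|^N .
\end{equation*}
\end{enumerate}
\end{theorem}

We use three standard facts about Gaussian measures \cite{Jan}. For a tuple $A=(j_1,\dots,j_n)$ of modes, write $|A|=n$, let $\phi_A$ and $\Lambda_A$ be the products over the tuple, and let $\wick{\phi_A}$ be the Wick product. First,
\begin{equation}\label{WickNorm}
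 \E\Bigl|\sum_{|A|=n}\alpha_A\wick{\phi_A}\Bigr|^2\leq n!\sum_{|A|=n}|\alpha_A|^2\Lambda_A^{-2}.
\end{equation}
Second, for symmetric coefficients $\alpha$ and $\beta$,
\begin{equation}\label{WickProduct}
 \sum_A\frac{\alpha_A}{|A|!}\wick{\phi_A}\cdot\sum_B\frac{\beta_B}{|B|!}\wick{\phi_B}=\sum_{A,B,L}\frac{\alpha_{A,L}\,\beta_{B,-L}\,\Lambda_L^{-2}}{|A|!\,|B|!\,|L|!}\wick{\phi_A\phi_B}.
\end{equation}
Third, by hypercontractivity, the $L^k$ norm of a polynomial of degree $n$ is at most $k^{n/2}$ times its $L^2$ norm. We also need the elementary bound
\begin{equation}\label{Convolution}
 \sum_{p'\in\Gamma}\la p'\ra^{\alpha-2}\la p-p'\ra^{\beta-2}\leq C\la p\ra^{\alpha+\beta-2},\qquad\alpha,\beta>0,\quad\alpha+\beta<2 .
\end{equation}

We first expand $F_\eps$ and $U_\eps$ in Wick products. Denote by $p_A$ and $q_A$ the sums over a tuple, and by $\rho_A$ the product of the eigenvalues $\rho_j$ of $\rho_\eps$.

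\begin{lemma}\label{LemmaWick}
There are equivariant polynomials $g_\eps:V\to W$ of degree $d_f$, converging at the rate $O(\eps)$ to a limit independent of $\rho$, such that
\begin{equation}\label{Expansion}
 F_\eps=\sum_A\frac{\rho_A\,g_A}{|A|!}\wick{\phi_A},\qquad m_\eps v_j=\sum_A\frac{\rho_A\,g_{A,j}}{|A|!}\wick{\phi_A},
\end{equation}
where $g_A=D^{|A|}g_\eps(0)(\nu_{j_1},\dots,\nu_{j_n})\,e_{p_A}$. Moreover, $Kg_A=q_Ag_A$.
\end{lemma}

\begin{proof}
The covariance of $\phi_\eps(\zeta)$ acts on the vectors of weight $a$ as a scalar $c_{\eps,a}$. Up to a finite sum that does not depend on $\eps$,
\begin{equation*}
 c_{\eps,a}-c_\eps=\sum_{|p|>R_0}\left(\frac{\rho(\eps^2|p+a(u)|^2)^2}{|p+a(u)|^2}-\frac{\rho(\eps^2|p|^2)^2}{|p|^2}\right).
\end{equation*}
The terms are $O(|p|^{-3})$ uniformly in $\eps$, by the mean value theorem, and they equal their values at $\eps=0$ when $|p|\leq c/\eps$. So $c_{\eps,a}-c_\eps$ converges at the rate $O(\eps)$.

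Let $\Delta_\eps$ be the constant coefficient Laplacian associated with this covariance, and put $g_\eps=e^{(\Delta_\eps-c_\eps\Delta)/2}f$. Then $f_\eps=e^{-\Delta_\eps/2}g_\eps$, which says that $F_\eps=\wick{g_\eps(\phi_\eps)}$ and $m_\eps=\wick{g_\eps'(\phi_\eps)}$. This is \eqref{Expansion}. The last claim is the equivariance of $g_\eps$.
\end{proof}

\begin{lemma}[Cancellation]\label{LemmaCancellation}
We have
\begin{equation}\label{UExpansion}
 2U_\eps=\sum_{A,B,L}\frac{\rho_A\rho_B\,\rho_L^2\Lambda_L^{-2}}{|A|!\,|B|!\,|L|!}\,\tau(A,L)\,\la g_{B,-L},g_{A,L}\ra\,\wick{\phi_A\phi_B},
\end{equation}
where $\tau(A,L)$ does not depend on $\eps$ and satisfies, in all non-zero terms,
\begin{equation}\label{TauBound}
 |\tau(A,L)|\leq C\la p_A\ra\la p_A+p_L\ra^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Expansion} and \eqref{WickProduct}, $\|F_\eps\|^2$ is the right hand side of \eqref{UExpansion} with $\tau=1$. Since $1/\bar{q}_j=q_j\Lambda_j^{-2}$ for high modes,
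\begin{equation*}
 \Tr(J^{-1}M_\eps)=\sum_{j\ \high}q_j\,\rho_j^2\Lambda_j^{-2}\,\la m_\eps v_{-j},G\,m_\eps v_j\ra .
\end{equation*}
Apply \eqref{WickProduct} again, adjoin $j$ to the contracted tuple, and symmetrize over the resulting tuple $L$. This replaces $q_j/(|L|-1)!$ by $q_L^\high/|L|!$, where $q_L^\high$ is the sum of the $q_j$ over the high modes in $L$.

The operator $G$ annihilates $g_{A,L}$ if $|p_A+p_L|\leq R_0$. In this case $\tau=1$, and \eqref{TauBound} is clear. Otherwise, $G$ multiplies $g_{A,L}$ by $(q_A+q_L)^{-1}$, and so
\begin{equation}\label{Cancellation}
 \tau(A,L)=1-\frac{q_L^\high}{q_A+q_L}=\frac{q_A+q_L^\low}{q_A+q_L}.
\end{equation}
The numerator is $O(\la p_A\ra)$, because the tuples have length at most $d_f$. If $g_{A,L}\neq0$, the denominator is the eigenvalue of a high mode of $W$, so its modulus is comparable to $\la p_A+p_L\ra$.
\end{proof}

Without the factor $\tau$, the sum over $L$ in \eqref{UExpansion} would diverge like $|\log\eps|^{|L|}$.

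\begin{proof}[Proof of Thm.~\ref{ThmEstimate}]
Fix $\gamma>0$ with $3d_f\gamma<1$ and $d_f\gamma<1-1/s$. A product of eigenvalues of $\rho_\eps$ differs from the corresponding product for $\rho_{\eps'}$ only if one of the momenta is at least $c/\eps$. Together with Lemma~\ref{LemmaWick}, this shows that on passing from $\eps$ to $\eps'$, each product of factors $\rho$ and $g$ in \eqref{Expansion} and \eqref{UExpansion} changes by at most
\begin{equation}\label{Change}
 C\eps^\gamma\prod\nolimits_j\la p_j\ra^\gamma ,
\end{equation}
where the product runs over the tuples involved. This is also true for two different cutoff functions.

\medskip

\emph{The bound on $U_\eps-U_{\eps'}$.} Only terms with $p_A+p_B=0$ occur in \eqref{UExpansion}. By \eqref{TauBound}, \eqref{Change} and \eqref{Convolution}, the coefficient of $\wick{\phi_A\phi_B}$ in $U_\eps-U_{\eps'}$ is at most
\begin{equation*}
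 C\eps^\gamma\prod_{j\in A,B}\la p_j\ra^\gamma\cdot\la p_A\ra\sum_{p\in\Gamma}\la p\ra^{d_f\gamma-2}\la p_A+p\ra^{-1}\leq C\eps^\gamma\la p_A\ra^{d_f\gamma}\prod_{j\in A,B}\la p_j\ra^\gamma .
\end{equation*}
Using \eqref{WickNorm}, and \eqref{Convolution} once more for the sums over $A$ and $B$ with $p_A=-p_B=p$, we get
\begin{equation*}
 \E|U_\eps-U_{\eps'}|^2\leq C\eps^{2\gamma}\sum_{p\in\Gamma}\la p\ra^{6d_f\gamma-4}\leq C\eps^{2\gamma}.
\end{equation*}
Hypercontractivity gives the bound in $L^k$.

\medskip

\emph{The bounds on $D_\eps$ and $\Xi_\eps$.} Let $P_i$ be the projection onto the modes with $2^i\leq\la p_j\ra<2^{i+1}$. Any multiplication operator $m$ satisfies $\|P_im\|_{2s}\leq C2^{i/s}\|m\|_{L^{2s}(\Sigma)}$, by interpolation between the Hilbert-Schmidt and the operator norm, and the same holds for $mP_i$. Summing a geometric series gives
\begin{equation}\label{Dyadic}
 \sum_{\max(i,i')=n}\bigl\|P_i\Lambda^{-1/2}m\Lambda^{-1/2}P_{i'}\bigr\|_{2s}\leq C2^{-n(1-1/s)}\|m\|_{L^{2s}(\Sigma)}.
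\end{equation}
The left hand side only depends on the truncation $m^{(n)}$ of $m$ to frequencies $|p|\leq2^{n+2}$, so we may replace $m$ by $m^{(n)}$ on the right. By \eqref{Expansion}, \eqref{WickNorm}, \eqref{Change} and \eqref{Convolution}, for every $\zeta\in\Sigma$,
\begin{equation*}
 \E\bigl|m_\eps^{(n)}(\zeta)-m_{\eps'}^{(n)}(\zeta)\bigr|^2\leq C\eps^{2\gamma}\sum_{|p|\leq2^{n+2}}\la p\ra^{2d_f\gamma-2}\leq C\eps^{2\gamma}2^{2nd_f\gamma}.
\end{equation*}
The same bound without the factor $\eps^{2\gamma}$ holds for $m_\eps^{(n)}$. By Minkowski's inequality and hypercontractivity, the $L^k(\mu)$ norm of $\|m_\eps^{(n)}-m_{\eps'}^{(n)}\|_{L^{2s}(\Sigma)}$ is thus at most $Ck^N\eps^\gamma2^{nd_f\gamma}$. Since $d_f\gamma<1-1/s$, we can sum \eqref{Dyadic} over $n$, which proves the claims for $D_\eps$.

Only the terms with $2^n\geq c/\eps$ contribute to $D_{\eps'}(\rho_\eps-\rho_{\eps'})$, so this operator obeys the required bound as well. Finally, the eigenvalues of $\partial\rho_\eps/\partial\bar{u}_\alpha$ are $O(\eps)$, and they vanish for $|p_j|\geq C/\eps$. Hence the Gaussian vector $b_{\eps,\alpha}$ satisfies
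\begin{equation*}
 \E\|b_{\eps,\alpha}\|^2\leq C\eps^2\sum_{|p|\leq C/\eps}\la p\ra^{-1}\leq C\eps .
\end{equation*}
This completes the proof of (i).

\medskip

\emph{The lower bound.} Put $\mathsf{l}=|\log\eps|$ and $\mathsf{F}=1+|f(\phi_\eps)|$, a function on $\Sigma$. As $c_\eps\leq C\mathsf{l}$, condition \eqref{Confining} gives the pointwise bound
\begin{equation}\label{Pointwise}
 |F_\eps-f(\phi_\eps)|+|m_\eps|+|\phi_\eps|\leq C\mathsf{l}^{d_f}\mathsf{F}^{1-\delta}.
\end{equation}
We have $\Theta\leq\frac12\|\phi_\eps\|^2$, and $\|D_\eps\|_{2s}\leq C\|m_\eps\|_{L^{2s}(\Sigma)}$ by \eqref{Dyadic}. By \eqref{MBound} and the Cauchy-Schwarz inequality,
\begin{equation*}
 |\Tr(J^{-1}M_\eps)|\leq C\|m_\eps\|^2\sup_{p'}\sum_{|p|\leq C/\eps}\la p\ra^{-1}\la p+p'\ra^{-1}\leq C\mathsf{l}\,\|m_\eps\|^2 ,
\end{equation*}
where $\|m_\eps\|$ is the norm in $L^2(\Sigma)$. Inserting \eqref{Pointwise}, we find
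\begin{equation*}
 \widetilde{U}_\eps\geq\int_\Sigma\Bigl(c\,\mathsf{F}^2-C\mathsf{l}^N\mathsf{F}^{2s(1-\delta)}\Bigr)-C .
\end{equation*}
Since $2s(1-\delta)<2$, the integrand is bounded below by $-C\mathsf{l}^{N'}$ for some $N'$. This is (ii).
\end{proof}

The next theorem, combined with Prop.~\ref{PropGaussian}, is Thm.~A.

\begin{theorem}[Convergence]\label{ThmConvergence}
As $\eps\to0$, the densities $\Psi_\eps$ converge in $L^k(\mu)$ for every $k<\infty$, uniformly in $u\in\mathcal{K}$. The limit does not depend on $\rho$.
\end{theorem}

\begin{proof}
We follow Nelson \cite{Ne}. By Thm.~\ref{ThmEstimate}(i) and H\"older's inequality, $\widetilde{U}_\eps-\widetilde{U}_{\eps'}$ has $L^k$ norm at most $Ck^N\eps^c$ for $\eps'\leq\eps$. So by (ii) and Chebyshev's inequality,
\begin{equation*}
 \mu\bigl(\widetilde{U}_{\eps'}<-C|\log\eps|^N-1\bigr)\leq\mu\bigl(|\widetilde{U}_\eps-\widetilde{U}_{\eps'}|>1\bigr)\leq\inf_{k\geq2}(Ck^N\eps^c)^k\leq\exp(-\eps^{-c'})
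\end{equation*}
for some $c'>0$ and all small $\eps$. For $\eps'>\eps$, the event on the left is empty, by (ii). Hence the lower tail of $\widetilde{U}_{\eps'}$ decays faster than any exponential, uniformly in $\eps'$. In other words, $e^{-\widetilde{U}_\eps}$ is bounded in every $L^k(\mu)$.

The vectors $y_{\eps,\alpha}$ converge in every $L^k(\mu)$, because $\sum_j\Lambda_j^{-3}<\infty$. By Lemma~\ref{LemmaPfaffian} and \eqref{MBound},
\begin{equation*}
 |\Psi_\eps|\leq Ce^{-\widetilde{U}_\eps}\Bigl(1+\|\Xi_\eps\|_{2s}+\sum\nolimits_\alpha\|y_{\eps,\alpha}\|\Bigr)^N ,
\end{equation*}
so $\Psi_\eps$ is bounded in every $L^k(\mu)$. By Thm.~\ref{ThmEstimate}(i), the quantities $U_\eps$, $M_\eps$ (in the norm $\|\cdot\|_s$) and the vectors and scalars of Prop.~\ref{PropGaussian} are Cauchy in $L^2(\mu)$, with limits independent of $\rho$. By the Lipschitz property in Lemma~\ref{LemmaPfaffian}, $\Psi_\eps$ is Cauchy in probability. All of this is uniform in $u$, and the theorem follows from uniform integrability.
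\end{proof}

\section{Anomaly Cancellation and Homotopy Invariance}\label{SectionAnomaly}

For $\gamma\in\Gamma^r$, the map $(e_{-\gamma_1},\dots,e_{-\gamma_r}):\Sigma\to T$ acts pointwise on $\F(V)$ and $\F(W)$. Combined with $u\mapsto u+\gamma$, this defines the \emph{large gauge transformation} $g_\gamma$. An observable $\xi$ is \emph{admissible} if $g_\gamma^*(E\xi)=E\xi$ for all $\gamma$. We put $\Jac=\C^r/\Gamma^r$.

\begin{proposition}[Gauge invariance]\label{PropGauge}
If $\xi$ is admissible, then $I_\eps^{t,t'}[\xi]$ is $\Gamma^r$-periodic. The function $E$ is $\Gamma^r$-periodic if and only if $\kappa=0$.
\end{proposition}

\begin{proof}
The map $g_\gamma$ takes the line with data $(p,a)$ to the line with data $(p-a(\gamma),a)$. It preserves complex coordinates and the eigenvalues $q_\ell$, and it fixes $\F(V^T)$ and $\F(W^T)$. It therefore preserves $\theta$ and the factors \eqref{Thom}, and it commutes with $F_\eps$. So it carries the expression \eqref{Factorization} at $u$ to the one at $u+\gamma$, up to inactive lines. This proves periodicity on a dense set, hence everywhere.

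For the second claim, let $\omega_1,\omega_2$ be a basis of $\Gamma$. Recall that for $\omega=m\omega_1+n\omega_2$,
\begin{equation*}
 \sigma(x+\omega)=(-1)^{m+n+mn}e^{\eta_\Gamma(\omega)(x+\omega/2)}\sigma(x),
\end{equation*}
where $\eta_\Gamma:\Gamma\to\C$ is additive and non-zero. Write $\gamma=m\omega_1+n\omega_2$ with $m,n\in\Z^r$, and let $\kappa(\cdot,\cdot)$ be the bilinear form of $\kappa$. Since $a(m)\equiv a(m)^2$ modulo two,
\begin{equation*}
 E(u+\gamma)=(-1)^{\kappa(m)+\kappa(n)+\kappa(m,n)}e^{-\kappa(\eta_\Gamma(\gamma),\,u+\gamma/2)}E(u).
\end{equation*}
The factor equals one for all $u$ and $\gamma$ precisely if $\kappa=0$.
\end{proof}

Thm.~B follows from Lemma~\ref{LemmaCutoff} and Prop.~\ref{PropGauge}, because both assertions pass to locally uniform limits. For a periodic form $\alpha$, we abbreviate
\begin{equation*}
 \int_\Jac\alpha:=(2\pi)^{-2r}\int_{\C^r/\Gamma^r}du_1\wedge\dots\wedge du_r\wedge\alpha .
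\end{equation*}

\begin{proposition}[Homotopy invariance]\label{PropHomotopy}
If $\xi$ is admissible and $Q\xi=0$, then
\begin{equation*}
 \int_\Jac I[\xi]=\int_\Jac I_\eps^{t,t'}[\xi]\qquad\text{for all }\eps,t,t'>0 .
\end{equation*}
\end{proposition}

\begin{proof}
Let $(\eps,t,t')$ depend smoothly on a parameter in $[0,1]$, and let $d_0$ be the differential in this parameter. Define a form $Z$ on $[0,1]\times\C^r$ by \eqref{DefI}, with $Q$ replaced by $Q+d_0$, with exponent $-(Q+d_0)(t\theta)$, and with the pullback taken along the whole family.

The estimate \eqref{Coercive} is uniform in the parameter. Formula \eqref{FreeLine} remains valid, since the only change on a line is that $t\,d\bar{q}$ becomes $t\,d\bar{q}+\bar{q}\,dt$. So the proofs of Lemma~\ref{LemmaCutoff} and Prop.~\ref{PropGauge} show that $Z$ is smooth and periodic, and that $(\bar\partial+d_0)Z=0$. By Stokes' theorem on $[0,1]\times\Jac$, the right hand side of the claim does not depend on $(\eps,t,t')$. Now let $\eps\to0$ with $t=t'=1$, and apply Thm.~A.
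\end{proof}

\section{The Localization Formula}\label{SectionLocalization}

In this section, the model is geometric and $\xi$ is an admissible observable with $Q\xi=0$. We first define $\xi_X$. On constant double loops $v\in V$, we have
\begin{equation*}
 \theta=\sum_\alpha\bar{u}_\alpha\beta_\alpha,\qquad\beta_\alpha=\tfrac12\la v,H_\alpha dv\ra,\qquad\iota_K\beta=\mathsf{g}u,\qquad\mathsf{g}_{\alpha\alpha'}=\tfrac12\la v,H_\alpha H_{\alpha'}v\ra .
\end{equation*}
The real matrix $\mathsf{g}$ is positive definite on $P$, as the action is free. The form $\omega=\mathsf{g}^{-1}\beta$ is a principal connection on $P\to X$, with values in $(i\R)^r$. Its curvature is $\Omega=d\omega$, and $-\Omega_\alpha$ represents the class $x_\alpha$ of \eqref{WittenClass}.

The form $\xi$ is $T$-invariant. Indeed, $Q^2\xi=0$, and $Q^2$ multiplies the component of $\Sigma\times T$-weight $(p,a)$ by $p+a(u)$, which for $(p,a)\neq0$ is non-zero on a dense set. Restrict $\xi$ to constant maps with values in $P$, discard the terms containing some $d\bar{u}_\alpha$, and call the result $\xi_P(u)$. We define $\xi_X$ as the horizontal part of the finite sum
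\begin{equation*}
 \bigl(e^{-\Omega\cdot\partial_u}\xi_P\bigr)(0),
\end{equation*}
where $\partial_u$ is the holomorphic derivative. This is the usual Cartan map, and $\xi_X$ is a form on $X$. If $\xi=\vartheta(u)$ is a holomorphic function, then $\xi_X$ represents $\vartheta(x)$.

\begin{proof}[Proof of Thm.~C]
By Prop.~\ref{PropHomotopy}, we are free to choose $\eps$, $t$ and $t'$. Take $\eps$ so large that $\rho(\eps^2|q|^2)=0$ whenever $|q|\geq\frac12\min_{p\neq0}|p|$. Then $c_\eps=0$, and so $f_\eps=f$. Let $B$ be a closed ball around zero that embeds into $\Jac$. We choose it so small that for $u\in B$, the operator $\rho_\eps$ is the projection onto the constants, and $q_j\neq0$ whenever $p_j\neq0$. We will let $t\to\infty$, with $t'=t^N$ for a large fixed $N\geq1$.

\medskip

\emph{Step 1: The complement of $B$.} Suppose that $K\phi=0$ and $F_\eps(\phi)=0$. The first equation says that only modes with $p_j=-a_j(u)$ occur in $\phi$, so $\phi_\eps=\phi$. By the second, $\phi(0)\in P$. This point has trivial stabilizer, so the weights occurring in it generate $\Z^r$. All of them satisfy $a(u)\in\Gamma$, and therefore $u\in\Gamma^r$.

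Together with \eqref{Coercive} and compactness, this gives
\begin{equation*}
 \la\phi,K\bar{K}\phi\ra+\|F_\eps(\phi)\|^2\geq c\bigl(1+\|\phi\|^2\bigr)\qquad\text{on }V_R,
\end{equation*}
for $u$ in a fundamental domain from which the interiors of $B$ and its translates have been removed. Here $R$ is fixed, and so large that all further lines are inactive. Hence $I_\eps^{t,t'}[\xi]$ is exponentially small in $t$ on $\Jac\setminus B$.

\medskip

\emph{Step 2: The non-constant modes.} For $u\in B$, the map $F_\eps$ only involves constants. On the finitely many non-constant lines on which $\xi$ depends, substitute $z\mapsto z/\sqrt{t}$. Integrating over all non-constant lines and using \eqref{FreeLine}, we obtain
\begin{equation*}
 I_\eps^{t,t'}[\xi]=E_1(u)\int_V\xi_t\wedge(t'f)^*\Th\wedge e^{-tQ\theta}.
\end{equation*}
Now $\Th$ is the Thom form of $W$, and $\xi_t$ is a polynomial form on $V$ of bounded degree. As $t\to\infty$, its coefficients converge in $C^\infty(B)$ to those of $\xi|_V$.

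\medskip

\emph{Step 3: Restriction to $P$.} The form $\xi_t\wedge e^{-tQ\theta}$ and its first derivatives on $V$ are bounded by $Ct^{N_0}(1+|v|)^{N_0}$, for some $N_0$ that does not depend on $N$. Outside a tubular neighborhood of $P$, we have $|f(v)|\geq c(1+|v|)$, so this region contributes an exponentially small amount. Inside, use $w=f(v)$ as normal coordinate and substitute $w\mapsto w/t'$. The component of top degree of $\Th$ has integral one, and each missing differential $dw$ costs a factor $1/t'$. Thus, for $N>N_0$,
\begin{equation*}
 I_\eps^{t,t'}[\xi]=\pm E_1(u)\int_P\xi_t\wedge e^{-tQ\theta}+O(t^{N_0-N}),
\end{equation*}
uniformly on $B$.

\medskip

\emph{Step 4: The integral over $B$.} On $P$, we have
\begin{equation*}
 Q\theta=\sum_\alpha d\bar{u}_\alpha\wedge\beta_\alpha+\bar{u}\cdot\mathsf{g}(u+\Omega'),\qquad\Omega':=\mathsf{g}^{-1}d\beta .
\end{equation*}
Moreover, $e^{-t\bar{u}\cdot\mathsf{g}(u+\Omega')}=e^{\Omega'\cdot\partial_u}e^{-t\bar{u}\cdot\mathsf{g}u}$. Integrate by parts in $u$; the boundary terms are exponentially small. For any family $h_t\to h$ in $C^\infty(B)$, this gives
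\begin{equation}\label{Laplace}
 t^r\int_Bh_t(u)\,e^{-t\bar{u}\cdot\mathsf{g}(u+\Omega')}\,d^{2r}u\longrightarrow\frac{\pi^r}{\det\mathsf{g}}\bigl(e^{-\Omega'\cdot\partial_u}h\bigr)(0),
\end{equation}
uniformly on $P$, where $d^{2r}u$ is Lebesgue measure.

Now expand $\exp(-t\sum d\bar{u}_\alpha\wedge\beta_\alpha)$. By \eqref{Laplace}, the terms with fewer than $r$ factors do not contribute to the limit. The remaining term is
\begin{equation*}
 \pm t^r\det(\mathsf{g})\,d\bar{u}_1\cdots d\bar{u}_r\,\omega_1\cdots\omega_r .
\end{equation*}
It removes the terms of $\xi_t$ that contain a $d\bar{u}_\alpha$, and it projects all other forms to their horizontal parts. In particular, it allows us to replace $\Omega'$ by $\Omega$.

We have $du_1\cdots du_r\,d\bar{u}_1\cdots d\bar{u}_r=\pm(2i)^rd^{2r}u$, and the fiber integral of $\omega_1\cdots\omega_r$ is $(2\pi i)^r$. Together with the factor $\pi^r$ in \eqref{Laplace}, these constants cancel the normalization $(2\pi)^{-2r}$ up to sign. Hence
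\begin{equation*}
 \int_\Jac I[\xi]=\lim_{t\to\infty}\int_\Jac I_\eps^{t,t'}[\xi]=\pm\int_XE_1(-\Omega)\wedge\xi_X .
\end{equation*}
The sign depends only on $r$, $\dim V$ and $\dim W$, and we orient $X$ so that it is positive. By \eqref{WittenClass}, the form $E_1(-\Omega)$ is the Chern-Weil representative of $\Wit(X)$, and this is the representative meant in \eqref{LocIntro}.
\end{proof}

\section{String Manifolds as Vacuum Manifolds}\label{SectionRealization}

We finally show that there are enough models. The homotopy class of $f$ at infinity carries the topology, and we produce it by the Pontryagin-Thom construction. For the equivariant embedding and tubular neighborhood theorems used below, see \cite{Br}.

\begin{proposition}[Realization]\label{PropRealization}
Let $P_0\to X_0$ be a principal $T$-bundle over a closed manifold, and let $V_0$, $W_0$ be representations of $T$. Suppose that we are given a stable isomorphism $TX_0\cong V_0-W_0$ of associated bundles, and orient $X_0$ by it. Then there is a geometric model with $V-W=V_0-W_0$ up to trivial summands, such that $P\to X$ consists of two copies of $P_0\to X_0$, both with the given orientation.
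\end{proposition}

\begin{proof}
After adding trivial summands to $V_0$ and $W_0$, we have an equivariant isomorphism $TP_0\oplus W_0\cong V_0$ over $P_0$. Embed $P_0$ equivariantly into a representation $V_1$, with normal bundle $\nu$. The normal bundle of $P_0$ in $V_1\oplus V_0$ is then
\begin{equation*}
 \nu\oplus V_0\cong\nu\oplus TP_0\oplus W_0\cong V_1\oplus W_0 .
\end{equation*}
Put $V=V_1\oplus V_0\oplus\R$ and $W=V_1\oplus W_0\oplus\R$, enlarging $V_1$ by a trivial summand if necessary to make $\dim V$ even.

Identify $V_1\oplus V_0$ with the open upper hemisphere of the unit sphere $S(V)$. Identify $S(W)$ with the one-point compactification of $V_1\oplus W_0$, in such a way that infinity is the north pole $\mathsf{n}$ and zero is $-\mathsf{n}$. Collapsing the complement of a tubular neighborhood of $P_0$ gives a smooth equivariant map $h$ from the upper hemisphere to $S(W)$. It equals $\mathsf{n}$ near the equator, and it has $-\mathsf{n}$ as a regular value with preimage $P_0$. Extend it to $S(V)$ by $h(-v)=h(v)$.

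By the Weierstrass approximation theorem and averaging over $T\times\{\pm1\}$, the map $h$ is a $C^1$-limit of even equivariant polynomials $\tilde{h}:V\to W$, restricted to $S(V)$. Multiplying the homogeneous parts of $\tilde{h}$ by powers of $|v|^2$, we may assume that $\tilde{h}$ is homogeneous of some even degree $d_f\geq2$. Set
\begin{equation*}
 f=\tilde{h}+\mathsf{n}.
\end{equation*}
If the approximation is good enough, $\tilde{h}$ has no zero on $S(V)$, so \eqref{Confining} holds.

In the coordinates $\varrho=|v|^{d_f}$ and $v'=v/|v|$, we have $f=\varrho\,\tilde{h}(v')+\mathsf{n}$. All zeros lie in the region $\frac12<\varrho<2$. On its closure, $f$ is $C^1$-close to $\varrho\,h(v')+\mathsf{n}$, whose zero set $\{1\}\times(P_0\sqcup-P_0)$ is regular. The linear homotopy between the two maps therefore has zero as a regular value throughout, and it gives an equivariant isotopy of zero sets.

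The map $v\mapsto-v$ commutes with $T$, and it preserves $f$ and the orientation of $V$. So it identifies the two copies as oriented manifolds. By construction, their orientation is the given one up to an overall sign, which we correct by the choice of orientation of $V^T$.
\end{proof}

\begin{proof}[Proof of Thm.~D]
Let $T=\mathrm{U}(1)^k$, with basic characters $L_1,\dots,L_k$ and first Chern classes $c_1,\dots,c_k\in H^2(BT;\Z)$. Take
\begin{equation*}
 V_0=\bigoplus_{\alpha=1}^kL_\alpha^{\oplus4},\qquad W_0=\bigoplus_{\alpha=1}^kL_\alpha^{\otimes2}.
\end{equation*}
Let $\mathsf{s}_j$ be the $j$-th power sum in the Pontryagin roots, so that $\mathsf{s}_1=p_1$. Then
\begin{equation*}
 \mathsf{s}_j(V_0-W_0)=(4-4^j)\sum_\alpha c_\alpha^{2j}.
\end{equation*}
So the level is zero, while $\mathsf{s}_2,\dots,\mathsf{s}_k$ are algebraically independent in $H^*(BT;\mathbb{Q})$. Hence there is a class $\mathsf{z}\in H_{4k}(BT;\mathbb{Q})$ on which every monomial in $\mathsf{s}_2,\dots,\mathsf{s}_k$ takes the same value as on $Y$. The monomials containing $\mathsf{s}_1$ vanish on both, since $Y$ is string.

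By the Pontryagin-Thom theorem \cite{St}, the bordism group of closed $4k$-manifolds $X_0$, equipped with a map to $BT$ and a stable isomorphism $TX_0\cong V_0-W_0$, is a stable homotopy group of the Thom spectrum of $W_0-V_0$. By the rational Hurewicz theorem and the Thom isomorphism, the fundamental class identifies its rationalization with $H_{4k}(BT;\mathbb{Q})$. So some such $X_0$ represents $N_0\mathsf{z}$, for an integer $N_0\geq1$.

The model of Prop.~\ref{PropRealization} has level zero, and its vacuum manifold has $N=2N_0$ times the Pontryagin numbers of $Y$. It does not depend on $\Gamma$. The formula for the partition function is Thm.~C with $\xi=1$.
\end{proof}

\begin{remark}
We have $\log(x/\sigma(x))=\sum_{j\geq2}G_{2j}x^{2j}/2j$, where $G_{2j}=\sum_{p\neq0}p^{-2j}$. The proof of Thm.~D allows us to prescribe the numbers of the monomials in $\mathsf{s}_2,\dots,\mathsf{s}_k$ arbitrarily, up to a common factor. Hence every rational polynomial of weight $2k$ in these Eisenstein series has a non-zero multiple that is the partition function of a model. In particular, the partition functions span the space of modular forms for $\mathrm{SL}_2(\Z)$ in each weight $2k\geq4$.
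\end{remark}

\begin{example}[Calabi-Yau manifolds]\label{ExampleCY}
Let $Y$ be a closed manifold with an $\mathrm{SU}(m)$-structure, $m\geq2$, and let $P_0$ be its frame bundle. Let $T\subset\mathrm{SU}(m)$ be the maximal torus, $a_1,\dots,a_m$ the weights of $\C^m$, and let $\beta$ run over the positive roots. The flag bundle $X_0=P_0/T$ has tangent bundle $\bigoplus L_{a_i}\oplus\bigoplus L_\beta$, so Prop.~\ref{PropRealization} applies with $W_0=0$. For $z\in\C$, put
\begin{equation*}
 \xi_z=\prod_\beta\sigma\bigl(\beta(u)\bigr)\prod_{i=1}^m\sigma\bigl(a_i(u)-z\bigr).
\end{equation*}
Then $E\xi_z$ is a constant multiple of $\prod_i\sigma(a_i(u)-z)/\sigma(a_i(u))$, which is periodic because $\sum a_i=0$. So $\xi_z$ is closed and admissible. The flag manifold has Euler characteristic $m!$, and Thm.~C gives
\begin{equation*}
 \int_\Jac I[\xi_z]=2\,m!\,(2\pi i)^{m(m-1)/2}\int_Y\prod_{i=1}^m\frac{y_i\,\sigma(y_i-z)}{\sigma(y_i)},
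\end{equation*}
where the $y_i$ are $2\pi i$ times the Chern roots of $Y$. Up to normalization, this is the two-variable elliptic genus of $Y$.
\end{example}

\end{document}
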